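# Isolated singularities of Nijenhuis operators and the Poincaré lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Nijenhuis operators at isolated singularities, that is, at points where the coefficients of the characteristic polynomial form a finite map. We prove that in every dimension, and in the smooth as well as the analytic category, such a germ is isomorphic to a weighted homogeneous polynomial one. Over $\mathbb C$, these germs are classified by a class of finite-index subgroups of the annular braid group. We establish a homotopy formula of Bernstein–Sato type, which shows that the Frölicher–Nijenhuis dg Lie algebra is quasi-isomorphic to an explicit finite-dimensional nilpotent one. We then determine which isolated singularities satisfy the Poincaré lemma. They are exactly those with a unity, those coming from the ordinary braid group, and, in the smooth category, those that are structurally stable. As computational examples, we treat reflection groups, planar graphs and modular curves.

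*2020 Mathematics Subject Classification.* 53A45, 58K50, 58H15, 32S25, 20F36.

*Keywords.* Nijenhuis operator, Frölicher–Nijenhuis cohomology, Poincaré lemma, normal form, stability, braid group.

## Introduction

A Nijenhuis operator on a manifold $M$ is a $(1,1)$-tensor $P$ such that
$$[PX,PY]=P\big([PX,Y]+[X,PY]-P[X,Y]\big)$$
for all vector fields $X,Y$. Equivalently, $P$ is a Maurer–Cartan element for the Frölicher–Nijenhuis bracket on $\Omega^\bullet(M,T_M)$. The differential $d=[P,-]_{\mathrm{FN}}$ then defines a dg Lie algebra, which controls the deformations of $P$. One says that $P$ satisfies the Poincaré lemma at a point if the complex of germs at that point is exact.

Bolsinov, Konyaev and Matveev [BKM1] made the description of singular points, and of the stable ones among them, a principal goal of Nijenhuis geometry. They found the normal form at differentially non-degenerate points, and they proved that an analytic Nijenhuis operator with linear part $\operatorname{diag}(x_1,\dots,x_n)$ is linearizable. Analytic $\mathrm{gl}$-regular operators were described in [BKM2]. Konyaev [Ko1, Ko2] solved the linearization problem in dimension two. Recently, Manenti and Scapucci [MS] proved formal and analytic linearization for eight linear parts in dimension three, leaving the smooth case open.

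Less is known about the cohomology. For $\operatorname{diag}(x_1,\dots,x_n)$, Bolsinov and Konyaev showed that it vanishes in degrees $0$ and $1$ and conjectured that it vanishes in all degrees. Song, Wang, Zhang and Zhou [SWZZ, Section 16] proved this by an explicit homotopy. Their result raises two questions: which singular points satisfy the Poincaré lemma, and what is the cohomology of the others?

In this paper, we answer these questions, and solve the normal form problem, for all *isolated singularities*. These are the points at which the coefficients of the characteristic polynomial form a finite map. For a holomorphic operator, this means that no nearby point has the same spectrum. We normalize $P(0)$ to be nilpotent; Remark 7.5 deals with other spectra. Our results hold in every dimension.

1. **Normal form** (Theorems 3.4 and 7.1). A formal, analytic or smooth germ with an isolated singularity is isomorphic, in its own category, to a polynomial one that is homogeneous for positive rational weights $w_1,\dots,w_n$.
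2. **Classification** (Theorem 3.5). Holomorphic germs correspond bijectively to the conjugacy classes of those finite-index subgroups of the annular braid group whose branched covering is smooth. In particular, there are no continuous moduli.
3. **Cohomology** (Theorems 4.1 and 5.2). The cohomology is that of the finite-dimensional subcomplex of negative weight. It is the same in all three categories, and its Euler characteristic is $n\prod_j(1-1/w_j)$.
4. **Poincaré lemma** (Theorem 7.3). The complex is exact if and only if $\mathrm H^1=0$, if and only if $\mathcal L_eP=\mathrm{Id}$ for some vector field $e$, if and only if the subgroup comes from the ordinary braid group. A contracting homotopy is then given by differential operators. For smooth germs, these conditions are equivalent to structural stability.

The diagonal operator is the case of the pure braid group. For non-isolated singularities we obtain one implication: the holomorphic Poincaré lemma implies smooth structural stability (Proposition 7.4).

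Several of our tools are adapted from other subjects. Finite coverings of the space of polynomials appear in singularity theory as Lyashko–Looijenga maps [Lo, He, Be], and the lifting of vector fields tangent to a discriminant goes back to Arnold [Ar1]. Vector fields $e$ as above, called unities, were studied by Antonov and Konyaev [AK]. Our weight argument on delta functions is inspired by the logarithmic comparison theorem of [CNM], and the homotopy formula by the theory of $b$-functions [Ka]. The smooth normal form follows the pattern of Conn's linearization theorem [Co].

This paper is organized as follows.

Part 1 (Sections 1–2) fixes notation and records a Cartan formula for the Frölicher–Nijenhuis complex.

Part 2 (Sections 3–5) concerns normal forms and cohomology. Section 3 proves the formal and analytic classification. Section 4 establishes the homotopy formula, and Section 5 deduces the cohomology from it.

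Part 3 (Sections 6–8) concerns smooth operators and stability. Section 6 contains a Nash–Moser iteration. Section 7 proves the smooth normal form and characterizes the Poincaré lemma. Section 8 gives examples.

# Part 1. Preliminaries

## 1. Notations

Throughout, $\mathbb K$ is $\mathbb R$ or $\mathbb C$, and $P$ is a germ of a Nijenhuis operator at the origin of $\mathbb K^n$. It may be formal, analytic or, if $\mathbb K=\mathbb R$, smooth. Isomorphisms and cohomology are taken in the same category. The Nijenhuis relation is equivalent to
$$\mathcal L_{Pv}P=P\,\mathcal L_vP\quad\text{for all vector fields }v.\tag{1.1}$$

Write $\det(t\,\mathrm{Id}-P)=t^n+\sigma_1t^{n-1}+\dots+\sigma_n$. We call $\sigma=(\sigma_1,\dots,\sigma_n)$ the *characteristic map*, and denote its Jacobi matrix by $J$. On the target we use coordinates $s_1,\dots,s_n$. We put $\chi_s(t)=t^n+\sum_k s_kt^{n-k}$ and let $\Delta(s)$ be the discriminant of $\chi_s$.

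Let $S$ be the matrix with first column $(-s_1,\dots,-s_n)^T$, ones on the superdiagonal, and zeros elsewhere. It is a Nijenhuis operator on the target. Where $\Delta\neq0$, the roots $t_1,\dots,t_n$ of $\chi_s$ are local coordinates, in which $S=\operatorname{diag}(t_1,\dots,t_n)$. By [BKM1, Section 2], every Nijenhuis operator satisfies
$$JP=S(\sigma)J.\tag{1.2}$$

We also use the splitting theorem [BKM1, Section 3]. Near any point $q$, a holomorphic Nijenhuis operator is a product $\bigoplus_cP_c$ on $\prod_cM_c$. Here $c$ runs over the eigenvalues of $P(q)$, and $P_c-c$ is nilpotent at $q$. In the real case, there is one factor for each real eigenvalue and one for each conjugate pair. A factor of the second kind is holomorphic for a canonical complex structure.

**Definition 1.1.** The *multiplicity* of $P$ is
$$\mu=\dim\mathbb K[[x]]/\big(\sigma_1-\sigma_1(0),\dots,\sigma_n-\sigma_n(0)\big),$$
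where smooth functions are replaced by their Taylor series. We say that $P$ has an *isolated singularity* if $\mu<\infty$. A *unity* of $P$ is a vector field $e$ with $\mathcal L_eP=\mathrm{Id}$.

The case $\mu=1$ is that of differentially non-degenerate points. Unless otherwise stated, $P(0)$ is nilpotent.

**Definition 1.2.** A *polynomial model* is a polynomial Nijenhuis operator $P$ on $\mathbb K^n$ with an isolated singularity at the origin, such that $\mathcal L_EP=P$ for
$$E=\sum_jw_jx_j\partial_j,\qquad w_j\in\mathbb Q_{>0}.$$

For a polynomial model, $\sigma_k$ is homogeneous of weight $k$. Hence $\sigma:\mathbb C^n\to\mathbb C^n$ is a finite map of degree $\mu=n!/\prod_jw_j$.

## 2. The Frölicher–Nijenhuis complex

In this section, we collect the identities that will be needed later.

Let $\mathrm C^k$ be the space of vector-valued $k$-forms, let $d=[P,-]_{\mathrm{FN}}$, and let $\mathrm H^\bullet_{\mathrm{FN}}(P)$ be the cohomology. Put $\lambda K=P\circ K$. By [SWZZ, Definition 6.1 and Proposition 12.1],
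$$d=\partial_P-\lambda\,\delta_{\mathrm{Lie}}.$$
Here $\delta_{\mathrm{Lie}}$ is the Chevalley–Eilenberg differential of the Lie algebra of vector fields with adjoint coefficients. The operator $\partial_P$ is the Chevalley–Eilenberg differential for the bracket $[X,Y]_P=[PX,Y]+(\mathcal L_XP)Y$ and the action $X\rhd Y=[PX,Y]$.

In particular, $dv=-\mathcal L_vP$ for a vector field $v$, and $d\,\mathrm{Id}=0$. An operator $P+R$ is Nijenhuis if and only if $dR=-\frac12[R,R]_{\mathrm{FN}}$.

Let $\iota_v$ denote contraction with $v$. For a $(1,1)$-tensor $G$, put
$$(i_GK)(X_1,\dots,X_k)=\sum_jK(X_1,\dots,GX_j,\dots,X_k).$$

**Lemma 2.1.** We have $d\lambda=\lambda d$ and
$$d\iota_v+\iota_vd=\mathcal L_{Pv}-\lambda\mathcal L_v-i_{\mathcal L_vP}.\tag{2.1}$$
If $\mathcal L_EP=P$, then the operator $W$, equal to $\mathcal L_E-k$ on $\mathrm C^k$, is a derivation of the bracket, commutes with $d$, and satisfies $W\lambda=\lambda(W+1)$.

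*Proof.* The form $d\lambda K-\lambda dK$ is an alternating sum of values of the Nijenhuis torsion, so it vanishes. The Cartan formulas for the two Chevalley–Eilenberg complexes are
$$\delta_{\mathrm{Lie}}\iota_v+\iota_v\delta_{\mathrm{Lie}}=\mathcal L_v,\qquad \partial_P\iota_v+\iota_v\partial_P=\mathcal L_{Pv}-i_{\mathcal L_vP}.$$
Since $\lambda$ commutes with $\iota_v$, they give (2.1). The last assertion holds because $\mathcal L_E$ and the degree are derivations of the bracket, and $WP=0$. ∎

In coordinates, these are identities between matrices of differential operators. They therefore hold on
$$\mathrm C^\bullet(F)=F\otimes\Lambda^\bullet(\mathbb C^n)^*\otimes\mathbb C^n$$
for any left module $F$ over the ring $\mathcal D$ of differential operators.

We will use the module $\mathcal B_q=\mathcal D/\mathcal D\mathfrak m_q$ of delta functions at a point $q$. It is the same whether $\mathcal D$ has polynomial coefficients or coefficients holomorphic near $q$. We may thus compute with it in any holomorphic coordinates centred at $q$. It has the basis $\partial^\alpha\delta$, each element is killed by a power of $\mathfrak m_q$, and
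$$x_j\partial_j(\partial^\alpha\delta)=-(\alpha_j+1)\,\partial^\alpha\delta.\tag{2.2}$$

# Part 2. Normal forms and cohomology

## 3. Polynomial normal forms and braid groups

In this section, we classify isolated singularities in the formal and analytic categories.

### 3.1. Finite characteristic maps

Let $\mathcal O$ be $\mathbb C[[x]]$ or $\mathbb C\{x\}$, and let $\mathcal O'$ be the corresponding ring in the variables $s$. Let $\sigma$ be any finite map germ with $\sigma(0)=0$. Then $\mathcal O'\subset\mathcal O$ is a finite extension and $\det J\ne0$. Since $\mathcal O$ is factorial, a meromorphic tensor is regular as soon as it is regular over every localization $\mathcal O_{(p)}$ with $p$ irreducible.

For such a $p$, write $(p)\cap\mathcal O'=(f)$ and $f\circ\sigma=up^m$ with $p\nmid u$. We call $f$ a *branch component* if $m\ge2$ for some $p$. Gradients are written as row vectors.

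**Lemma 3.1.** We have
$$J\mathcal O_{(p)}^n=\{\xi\in\mathcal O_{(p)}^n:\ \nabla f\cdot\xi\in p^{m-1}\mathcal O_{(p)}\}.$$
In particular, $p$ divides $\det J$ if and only if $m\ge2$.

*Proof.* Let $\kappa$ be the residue field of $\mathcal O_{(p)}$. By Weierstrass preparation, $\nabla p$ and $\nabla f$ are nonzero in $\kappa^n$. A vector $X\in\kappa^n$ with $\nabla p\cdot X=0$ defines a derivation $\mathcal O/p\to\kappa$. If $JX=0$, this derivation kills $\mathcal O'/f$. It then kills the finite extension $\mathcal O/p$, so $X=0$.

The chain rule gives $\nabla f\cdot J=p^{m-1}\omega$, where $\omega=mu\nabla p+p\nabla u$. Choose a basis $X_1,\dots,X_n$ of $\mathcal O_{(p)}^n$ with $\omega X_1=1$ and $\omega X_i=0$ for $i\ge2$. The vectors $JX_2,\dots,JX_n$ lie in $\ker\nabla f$ and, by the first paragraph, are independent modulo $p$. So they form a basis of $\ker\nabla f$. As $\nabla f\cdot JX_1=p^{m-1}$, the claim follows. ∎

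**Lemma 3.2.** Let $f\in\mathcal O'$ be irreducible, and let $\kappa'$ be the fraction field of $\mathcal O'/f$. Then $\nabla f$ is a left eigenvector of $S$ over $\kappa'$ if and only if $f$ divides $s_n\Delta$.

*Proof.* The left eigenvectors of $S$ are the multiples of $(a^{n-1},\dots,a,1)$, where $\chi_s(a)=0$. Let $a\in\kappa'$ be a root. Each vector in $\ker\nabla f\subset\kappa'^n$ defines a derivation $D$ of $\kappa'$, and
$$\chi_s'(a)\,Da+\sum_ka^{n-k}Ds_k=0.$$
Thus $\nabla f$ is proportional to $(a^{n-1},\dots,1)$ if and only if either $\chi_s'(a)=0$, or $Da=0$ for all such $D$.

In the first case $f$ divides $\Delta$. Conversely, if $f$ divides $\Delta$, then $\chi_s$ has a unique double root, which lies in $\kappa'$.

In the second case, choose linear coordinates such that $\mathcal O'/f$ is finite over the power series ring in $n-1$ of them. The partial derivatives of that ring extend to derivations $D$ as above. They therefore kill the coefficients of the minimal polynomial of $a$, and so $a\in\mathbb C$. Since $\chi_0(t)=t^n$, we get $a=0$, and $f$ divides $s_n$. Conversely, for $f=s_n$ one can take $a=0$. ∎

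**Proposition 3.3.** The germ $\sigma$ is the characteristic map of a Nijenhuis operator $P$ if and only if all its branch components divide $s_n\Delta$. In this case:

1. $P$ is unique;
2. there is a unique vector field $E$ with $\mathcal L_EP=P$;
3. $P$ has a unity if and only if all branch components divide $\Delta$, and the unity is unique.

*Proof.* By (1.2), the only candidate is $P=J^{-1}S(\sigma)J$. This is a meromorphic Nijenhuis operator with characteristic map $\sigma$. It is regular over $\mathcal O_{(p)}$ if and only if $S(\sigma)$ preserves the lattice in Lemma 3.1. For $m=1$ there is no condition.

Let $m\ge2$. The image of the lattice in $\kappa^n$ is $\ker\nabla f$. Regularity therefore forces $\nabla f$ to be a left eigenvector of $S$ over $\kappa$, and hence over $\kappa'$. Conversely, if $\nabla f\,S\equiv a\nabla f$ modulo $f$, the same holds modulo $p^m$, and the lattice is preserved. Lemma 3.2 now gives the first assertion and (1).

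On the target, consider the polynomial vector fields $E^\flat=\sum t_i\partial_{t_i}$ and $e^\flat=\sum\partial_{t_i}$. They satisfy $\mathcal L_{E^\flat}S=S$ and $\mathcal L_{e^\flat}S=\mathrm{Id}$. The first is tangent to $\Delta=0$ and to $s_n=0$. The second is tangent to $\Delta=0$ but not to $s_n=0$. By Lemma 3.1, $E^\flat$ has a regular lift, and $e^\flat$ has one if and only if $s_n$ is not a branch component.

Finally, a meromorphic vector field $X$ with $\mathcal L_XP=0$ kills every $\sigma_k$, and so vanishes. Hence these lifts are the only possible solutions in (2) and (3). ∎

### 3.2. The classification

**Theorem 3.4.** Let $P$ be a formal or analytic germ over $\mathbb K$ with an isolated singularity.

1. $P$ is isomorphic to a polynomial model. Every formal isomorphism between two polynomial models is polynomial.
2. If $P$ has a unity $e$, the model can be chosen so that
$$w_1=1,\qquad e=\partial_1,\qquad Pe=E,\qquad P=x_1\mathrm{Id}+A(x_2,\dots,x_n).$$

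*Proof.* (1) Apply Proposition 3.3, after complexifying if $\mathbb K=\mathbb R$. In that case $E$ is real by uniqueness. We have $E\sigma_k=k\sigma_k$. If $E(0)\neq0$, the integral curve of $E$ through the origin would lie in $\sigma=0$, contradicting $\mu<\infty$. So $E(0)=0$.

In formal Poincaré–Dulac coordinates, $E=E_s+E_n$ with $E_s=\sum w_jx_j\partial_j$. This is the Jordan decomposition of $E$ on each $\mathcal O/\mathfrak m^N$. The $\sigma_k$ are eigenvectors of $E$, so $E_n\sigma_k=0$ for all $k$, and thus $E_n=0$.

Since $\mu<\infty$, for each $j$ some $\sigma_k$ contains a pure power $x_j^a$. Hence $w_j=k/a\in\mathbb Q_{>0}$. As the eigenvalues are real and positive, the Poincaré–Dulac theorem [Ar2] provides coordinates that are real if $E$ is real, and convergent if $E$ is convergent.

The equation $\mathcal L_EP=P$ says that the entry $P^i_j$ has weight $1+w_i-w_j$, so it is a polynomial. A formal isomorphism between models intertwines their fields $E$, by uniqueness. It is therefore weighted homogeneous, and so polynomial.

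(2) By (1.1) we have $\mathcal L_{Pe}P=P$, so $Pe=E$. Similarly $\mathcal L_{[e,E]}P=\mathrm{Id}$, so $[e,E]=e$. Thus $e$ lowers weights by one.

The function $x_1=\frac1n\operatorname{tr}P$ has weight $1$, and $e(x_1)=1$. Complete it to a system of homogeneous coordinates by $y_2,\dots,y_n$, and put
$$x_j=\sum_{m\ge0}\frac{(-x_1)^m}{m!}\,e^m(y_j),\qquad j\geq 2.$$
These finite sums are homogeneous, agree with $y_j$ on $x_1=0$, and are killed by $e$. In the new coordinates $e=\partial_1$ and $\mathcal L_e(P-x_1\mathrm{Id})=0$. ∎

The set $U=\{s\in\mathbb C^n:s_n\Delta\ne0\}$ is the configuration space of $n$ points in $\mathbb C^*$. Its fundamental group $\mathrm{ABr}_n$ is the annular braid group. Filling in the hyperplane $s_n=0$ gives a surjection $\mathrm{ABr}_n\to\mathrm{Br}_n$ onto the ordinary braid group.

Let $\Gamma\subset\mathrm{ABr}_n$ have finite index. By the Grauert–Remmert theorem [GR], the associated covering of $U$ extends uniquely to a finite map $M_\Gamma\to\mathbb C^n$ with $M_\Gamma$ normal. We call $\Gamma$ *smooth* if $M_\Gamma$ is smooth above the origin.

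**Theorem 3.5.** Isomorphism classes of holomorphic Nijenhuis germs of dimension $n$ and multiplicity $\mu$, nilpotent at the origin, are in bijection with conjugacy classes of smooth subgroups $\Gamma\subset\mathrm{ABr}_n$ of index $\mu$. In particular, they are finite in number. A germ has a unity if and only if $\Gamma$ is the preimage of a subgroup of $\mathrm{Br}_n$.

*Proof.* Take a polynomial model. By Proposition 3.3 and homogeneity, $\sigma^{-1}(U)\to U$ is a connected unbranched covering of degree $\mu$. It defines a subgroup $\Gamma$ with $M_\Gamma=\mathbb C^n$. By Theorem 3.4(1), isomorphic models give conjugate subgroups. Since $M_\Gamma$ is unique and $\sigma$ determines $P$, the converse also holds.

Now let $\Gamma$ be smooth. Weighted scaling gives a basis of neighbourhoods $V$ of the origin for which $U\cap V\to U$ is a homotopy equivalence. The preimage of each $V$ in $M_\Gamma$ is therefore connected, so there is just one point above the origin. The germ of $M_\Gamma\to\mathbb C^n$ at this point satisfies the condition of Proposition 3.3. The resulting Nijenhuis germ has subgroup $\Gamma$.

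The covering is unbranched along $s_n=0$ exactly when the meridians of this hyperplane act trivially on the cosets of $\Gamma$. This means that $\Gamma$ contains the kernel of $\mathrm{ABr}_n\to\mathrm{Br}_n$. Finiteness holds because $\mathrm{ABr}_n$ is finitely generated. ∎

## 4. A homotopy formula

In this section, $P$ is a polynomial model and $W$ is the operator of Lemma 2.1. We call a monic polynomial *negative* if all its roots are negative rational numbers. This includes the constant $1$.

**Theorem 4.1.** There are a negative polynomial $b$ and a differential operator $h:\mathrm C^\bullet\to\mathrm C^{\bullet-1}$, with coefficients in $\mathbb K[x]$ and commuting with $W$, such that
$$dh+hd=b(W).\tag{4.1}$$
If $P$ has a unity, one can take $b=1$.

We first prove the corresponding statement for delta functions.

**Lemma 4.2.** Let $q\in\mathbb C^n$. Every cohomology class of $\mathrm C^\bullet(\mathcal B_q)$ is killed by $b(W)$ for some negative polynomial $b$. If $P$ has a unity, then $\mathrm C^\bullet(\mathcal B_q)$ is acyclic.

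*Proof.* We will use the following observation twice.

$(*)$ Let $T$ be a diagonalizable operator with negative rational eigenvalues. Suppose that $N$ maps the eigenspace of each $a$ into the sum of the eigenspaces of $a+1,a+2,\dots$. Then every vector is killed by a negative polynomial in $T+N$. In particular, $T+N$ is bijective.

Indeed, an eigenvector with eigenvalue $a$ is killed by $\prod_{0\le j<-a}(T+N-a-j)$.

Split the germ at $q$ as $\bigoplus_cP_c$ on $\prod_cM_c$. Since $\sigma$ is finite, each $P_c-c$ has an isolated singularity. The fields $E$ and, if it exists, $e$ preserve the spectral projectors, because $\mathcal L_Eg(P)=Pg'(P)$ and $\mathcal L_eg(P)=g'(P)$ vanish for locally constant $g$. So these fields are sums of vector fields on the factors.

If $c\ne0$, applying $P_c^{-1}$ to the component of $E$ on $M_c$ gives a unity of $P_c$, by (1.1). If $P$ has a unity, then so does every $P_c$.

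Write $\mathrm C^\bullet(\mathcal B_q)=\bigoplus_c\mathrm C_c$, where $\mathrm C_c$ consists of the forms with values in $T_{M_c}$. These are the generalized eigenspaces of $\lambda$, so they are subcomplexes. They are also preserved by $W$.

Fix $c$. By Theorem 3.4, choose coordinates $x$ on $M_c$ in which $P_c-c$ is a polynomial model. For the rest of this proof, $w_j$ denotes the weights of this factor, and $E_c=\sum w_jx_j\partial_j$. Let $z$ be coordinates on the other factors. A basis of $\mathrm C_c$ is
$$\partial_x^\alpha\partial_z^\beta\delta\ \ \mathrm dx_I\wedge\mathrm dz_{I'}\otimes\partial_{x_l}.$$
By (2.2), the operator $W_c=\mathcal L_{E_c}-|I|$ is diagonal in this basis, with eigenvalues
$$-\sum_jw_j(\alpha_j+1)+\sum_{i\in I}(w_i-1)-w_l.\tag{4.2}$$
These numbers are negative. If $w_1=1$, they remain negative when the term $j=1$ is deleted from the first sum.

*Step 1: if $P_c$ has a unity, then $\mathrm C_c$ is acyclic.* Use the coordinates of Theorem 3.4(2), and take $v=\partial_1$ in (2.1). Then $Pv=c\,\partial_1+E_c$ and $i_{\mathcal L_vP}=|I|$. On $\mathrm C_c$ we have $\lambda=c+x_1+A$. Hence
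$$d\iota_v+\iota_vd=(W_c-x_1\partial_1)-A\partial_1.$$
The operator $T=W_c-x_1\partial_1$ is diagonal. Its eigenvalues are given by (4.2) without the term $j=1$, so they are negative.

Since $\mathcal L_{E_c}A=A$ and $A$ does not depend on $x_1$, we have $[T,A\partial_1]=A\partial_1$. By $(*)$, the null-homotopic chain map $d\iota_v+\iota_vd$ is bijective. So $\mathrm C_c$ is acyclic.

This proves the last assertion of the lemma, and leaves only the summand $\mathrm C_0$.

*Step 2: the summand $\mathrm C_0$.* Write $P=P_0\oplus P'$ and $E=E_0+E'$, where $P'$ is invertible. For $j\ge-1$, put $v_j=(P')^{-j-1}E'$. Then $Pv_j=v_{j-1}$ for $j\ge0$. By (1.1), $\mathcal L_{v_j}P=(P')^{-j}$, extended by zero on $T_{M_0}$. On $\mathrm C_0$, define
$$\eta=\sum_{j\ge0}\lambda^j\iota_{v_j}.$$
For a fixed $K\in\mathrm C_0$, a single power of $\mathfrak m_q$ kills all the elements $\iota_{v_j}K$, $\mathcal L_{v_j}K$ and $i_{(P')^{-j}}K$. Since $P_0$ is nilpotent at $q$, the sums here and below are finite on each $K$.

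By (2.1), the Lie derivatives telescope, and we get
$$d\eta+\eta d=\mathcal L_{E'}-|I'|-N,\qquad N=\sum_{j\ge1}\lambda^j\,i_{(P')^{-j}}.$$
Thus $W$ is chain homotopic to $W_0+N$. The operator $\lambda$ raises the eigenvalues of $W_0$ by one, and $i_{(P')^{-j}}$ commutes with $W_0$. The lemma now follows from (4.2) and $(*)$. ∎

*Proof of Theorem 4.1.* Let $\mathbf k\subset\mathbb K$ be the field generated by the coefficients of $P$. Put $\mathcal R=\mathbf k[x]$, and let $\mathcal D$ be the Weyl algebra over $\mathbf k$. Then $Q=\mathrm C^\bullet(\mathcal D)$ is a bounded complex of finitely generated free right $\mathcal D$-modules. The right-linear maps between its terms are precisely the matrices of differential operators.

Let $\Sigma$ be the multiplicative set of negative polynomials in $W$. If $P$ has a unity, take $\Sigma=\{1\}$ instead. Then $\Sigma^{-1}Q$ is a complex of flat right $\mathcal R$-modules. We show that it is acyclic, by a standard fibrewise argument (cf. [Ne]).

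Suppose not. Choose an ideal $I\subset\mathcal R$ that is maximal among those for which $\Sigma^{-1}Q\otimes_{\mathcal R}\mathcal R/I$ is not acyclic. Flatness and a prime filtration of $\mathcal R/I$ show that $I$ is prime. For $g\notin I$, the exact sequence
$$0\to\mathcal R/I\xrightarrow{\ g\ }\mathcal R/I\to\mathcal R/(I,g)\to0$$
shows that $g$ acts invertibly on the cohomology. Hence $\Sigma^{-1}Q\otimes_{\mathcal R}\operatorname{Frac}(\mathcal R/I)$ is not acyclic.

Embed $\operatorname{Frac}(\mathcal R/I)$ into $\mathbb C$ over $\mathbf k$. The resulting map $\mathcal R\to\mathbb C$ is evaluation at a point $q\in\mathbb C^n$. After this field extension, our complex becomes $\Sigma^{-1}\mathrm C^\bullet(\mathcal B_q)$, which is acyclic by Lemma 4.2. This is a contradiction.

So every cohomology class of $Q$ is killed by an element of $\Sigma$. Since $\mathcal D$ is Noetherian and $W$ is right-linear, a single $\beta\in\Sigma$ kills them all.

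We claim that $\beta^{n+1}$ is null-homotopic. Suppose that a chain map $g:Q\to Q$ vanishes in degrees greater than $j$. Then $g(Q^j)$ consists of cocycles, so $\beta g(Q^j)$ consists of coboundaries. As $Q^j$ is free, $\beta g=d\gamma$ on $Q^j$ for some $\gamma:Q^j\to Q^{j-1}$. Thus $\beta g$ is homotopic to a chain map that vanishes in degrees at least $j$. Starting from $g=\mathrm{Id}$ and $j=n$, we obtain the claim.

This gives (4.1) with $b(W)=\beta^{n+1}$. Finally, $[W,-]$ is diagonalizable on matrices of polynomial differential operators, and it kills $d$ and $b(W)$. We may therefore replace $h$ by its component of weight zero. ∎

## 5. Cohomology of isolated singularities

In this section, we deduce the cohomology of a polynomial model from (4.1).

The monomial $x^\alpha\,\mathrm dx_I\otimes\partial_l$ is an eigenvector of $W$, with *weight*
$$\sum_jw_j\alpha_j+\sum_{i\in I}(w_i-1)-w_l.$$
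Let $\mathrm C^\bullet_{<0}$ be the span of the monomials of negative weight. It is finite-dimensional. Since weights add under the bracket, it is a nilpotent dg Lie algebra.

Let $\mathrm C^\bullet_{\ge0}$ and $\mathrm C^\bullet_{>0}$ consist of the forms whose Taylor series contain only non-negative, respectively positive, weights. These are subcomplexes preserved by $h$, and $\mathrm C^\bullet=\mathrm C^\bullet_{<0}\oplus\mathrm C^\bullet_{\ge0}$.

We write $\|\cdot\|_j$ for the $C^j$-norm on the closed ball $B_r$ about the origin. Constants are independent of $r\le1$.

**Lemma 5.1.** For $a<0$, the operator $W-a$ is bijective on $\mathrm C^\bullet_{\ge0}$ and on $\mathrm C^\bullet_{>0}$. This holds for formal, analytic and smooth germs, and for smooth forms on $B_r$. In the last case there is an integer $\ell$ such that
$$\|(W-a)^{-1}K\|_j\le C_j\|K\|_{j+\ell}\qquad\text{for all }j.$$

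*Proof.* The formal case is clear. For $0<\tau\le1$, put $\rho_\tau(x)=(\tau^{w_1}x_1,\dots,\tau^{w_n}x_n)$, and put $\tau^WK=\tau^{-k}\rho_\tau^*K$ for $K\in\mathrm C^k$. Suppose that the Taylor series of $K$ has only weights at least $\varepsilon$, where $0\le\varepsilon\le1$.

A component of $\tau^WK$ has the form $\tau^{-m}g(\rho_\tau x)$. Here $m$ belongs to a fixed finite set, and the Taylor series of $g$ has weighted order at least $m+\varepsilon$. Choose $\ell$ with $\ell\min_jw_j\ge m+1$ for all these $m$. Applying Taylor's formula of order $\ell$ to the derivatives of $g$, we obtain
$$\|\tau^WK\|_j\le C_j\,\tau^\varepsilon\|K\|_{j+\ell}.\tag{5.1}$$
Hence $\int_0^1\tau^{-a-1}\tau^WK\,\mathrm d\tau$ converges and satisfies the stated bound. It inverts $W-a$, because $\tau\partial_\tau\tau^W=W\tau^W$. The same integral on complex balls gives the analytic case. ∎

**Theorem 5.2.** Let $P$ be a polynomial model. In each of the formal, analytic and smooth categories, the inclusion $\mathrm C^\bullet_{<0}\hookrightarrow\mathrm C^\bullet$ is a quasi-isomorphism of dg Lie algebras. In particular, $\mathrm H^\bullet_{\mathrm{FN}}(P)$ is finite-dimensional and independent of the category. Moreover, $\mathrm H^0_{\mathrm{FN}}(P)=0$, and
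$$\sum_k(-1)^k\operatorname{tr}\big(z^W\mid\mathrm H^k_{\mathrm{FN}}(P)\big)=\Big(\sum_lz^{-w_l}\Big)\prod_j\frac{1-z^{w_j-1}}{1-z^{w_j}}.$$
Consequently,
$$\sum_k(-1)^k\dim\mathrm H^k_{\mathrm{FN}}(P)=n\prod_j\Big(1-\frac1{w_j}\Big).\tag{5.2}$$

*Proof.* By Theorem 4.1 and Lemma 5.1, $b(W)^{-1}h$ is a contracting homotopy of $\mathrm C^\bullet_{\ge0}$. This proves the first assertion. A vector field preserving $P$ kills every $\sigma_k$, so $\mathrm H^0_{\mathrm{FN}}(P)=0$.

The right-hand side of the trace formula, expanded in increasing powers of $z$, is the alternating character of the formal complex. Each weight space of that complex is a finite-dimensional subcomplex, so this equals the alternating character of the cohomology. Letting $z\to1$ gives (5.2). ∎

# Part 3. Smooth normal forms and stability

## 6. A Nash–Moser iteration

In this section, we pass from homotopy operators to changes of coordinates. We treat two situations together.

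**(a)** $P$ is a smooth Nijenhuis operator on $B_1$, and $H$ is a differential operator with $dH+Hd=\mathrm{Id}$. We put $F^\bullet=\mathrm C^\bullet$.

**(b)** $P$ is a real polynomial model. We put $F^\bullet=\mathrm C^\bullet_{>0}$ and $H=b(W)^{-1}h$.

In both cases there is an integer $\ell\ge1$ such that, on $F^\bullet(B_r)$ for $\frac12\le r\le1$,
$$dH+Hd=\mathrm{Id},\qquad\|HK\|_j\le C_j\|K\|_{j+\ell}.$$
In case (b), we enlarge $\ell$ so that all monomial vector fields of weight at most $0$ have degree at most $\ell$.

**Proposition 6.1.** There are $p\in\mathbb N$ and $\varepsilon>0$ with the following property. If $R\in F^1(B_1)$, $\|R\|_p\le\varepsilon$ and $P+R$ is Nijenhuis, then $\Phi^*(P+R)=P$ for a smooth embedding $\Phi:B_{1/2}\to B_1$. In case (b), $\Phi(0)=0$.

*Proof.* We use the standard smoothing operators, interpolation inequalities, and tame estimates for products and compositions on balls [Ha, Co]. In particular, for $\theta\ge1$ there are operators $\Pi_\theta$ on $F^0(B_r)$ such that, for $\ell\le j\le j'$,
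$$\|\Pi_\theta X\|_{j'}\le C\theta^{j'-j}\|X\|_j,\qquad\|X-\Pi_\theta X\|_j\le C\theta^{j-j'}\|X\|_{j'},$$
with $C$ depending only on $j,j'$. In case (b), they are obtained by following the usual smoothing by the removal of the Taylor terms of weight at most $0$. This projection is bounded in $C^j$ for $j\geq\ell$.

Put $m=2\ell$, $a=2m+2$ and $p=10m$.

*Step 1: one correction.* Let $R\in F^1(B_r)$, with $P+R$ Nijenhuis and $\|R\|_m\le1$. Put $X=\Pi_\theta HR$. Then
$$\|X\|_j\le C_j\|R\|_{j+\ell}\quad(j\ge\ell),\qquad\|X\|_{j+1}\le C_j\theta^m\|R\|_j\quad(j\ge m).\tag{6.1}$$
Suppose that $\|X\|_1$ is small and that $\phi=\mathrm{id}+X$ maps $B_{r'}$ into $B_r$. Define $R'=\phi^*(P+R)-P$ on $B_{r'}$.

Then $P+R'$ is Nijenhuis and $R'\in F^1$. Indeed, in case (b) the field $X$ has positive weight, so pulling back changes the Taylor series only by terms of higher weight.

Since $\mathcal L_XP=-dX$ and $dR=-\frac12[R,R]_{\mathrm{FN}}$, we have
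$$R'=-\tfrac12H[R,R]_{\mathrm{FN}}+d(1-\Pi_\theta)HR+(\phi^*P-P-\mathcal L_XP)+(\phi^*R-R).$$
The $C^0$-norms of the four terms are bounded by constant multiples of
$$\|R\|_{\ell+1}^2,\qquad\theta^{m-p}\|R\|_p,\qquad\|X\|_1^2,\qquad\|X\|_1\|R\|_1.$$
Therefore
$$\|R'\|_0\le C\|R\|_m^2+C\theta^{m-p}\|R\|_p.\tag{6.2}$$
The tame estimates also give $\|R'\|_j\le C_j(1+\|R\|_j+\|X\|_{j+1})$. By (6.1),
$$1+\|R'\|_j\le C_j\theta^m(1+\|R\|_j)\qquad(j\ge m).\tag{6.3}$$

*Step 2: iteration.* Put $r_\nu=\frac12+2^{-\nu-1}$ and $\theta_{\nu+1}=\theta_\nu^{3/2}$, with $\theta_0$ large. Take $\varepsilon=\theta_0^{-a}$. Starting from $R_0=R$, apply Step 1 with $\theta=\theta_\nu$ to obtain $X_\nu$ on $B_{r_\nu}$ and $R_{\nu+1}$ on $B_{r_{\nu+1}}$. We prove by induction that
$$\|R_\nu\|_0\le\theta_\nu^{-a},\qquad1+\|R_\nu\|_p\le\theta_\nu^a.\tag{6.4}$$

These bounds hold for $\nu=0$. If they hold for $\nu$, interpolation gives $\|R_\nu\|_m\le C\theta_\nu^{-4a/5}$. By (6.1), $\|X_\nu\|_1$ satisfies a bound of the same form, so Step 1 applies when $\theta_0$ is large. Now (6.2) and (6.3) give
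$$\|R_{\nu+1}\|_0\le C\theta_\nu^{-8a/5}+C\theta_\nu^{a-9m},\qquad1+\|R_{\nu+1}\|_p\le C\theta_\nu^{a+m}.$$
We have $a-9m<-3a/2$ and $a+m<3a/2$. Hence (6.4) holds for $\nu+1$, provided $\theta_0$ is large enough to absorb the constants.

*Step 3: convergence.* Fix $j\ge m$. By (6.3), the ratio $(1+\|R_\nu\|_j)/\theta_\nu^a$ is non-increasing once $\theta_\nu\ge C_j$. So $\|R_\nu\|_j=O(\theta_\nu^a)$ for every $j$. Interpolating between the orders $0$ and $4j$ gives $\|R_\nu\|_j=O(\theta_\nu^{-a/2})$.

By (6.1), $\sum_\nu\|X_\nu\|_j<\infty$ for every $j$. Moreover, $\sum_\nu\|X_\nu\|_1$ is small for large $\theta_0$. By the chain rule, the compositions
$$\Phi_\nu=(\mathrm{id}+X_0)\circ\dots\circ(\mathrm{id}+X_\nu)$$
converge in $C^\infty(B_{1/2})$ to a map $\Phi$ that is $C^1$-close to the identity. Since $\Phi_\nu^*(P+R)=P+R_{\nu+1}$, we get $\Phi^*(P+R)=P$. In case (b), every $X_\nu$ vanishes at the origin. ∎

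## 7. Smooth normal forms and the Poincaré lemma

In this section, we prove the remaining main results.

### 7.1. Smooth normal forms

**Theorem 7.1.**

1. Let $P$ be a real polynomial model, and let $P+R$ be a smooth (respectively analytic) Nijenhuis germ with $R\in\mathrm C^1_{>0}$. Then $P+R$ is smoothly (respectively analytically) isomorphic to $P$.
2. Every smooth Nijenhuis germ with an isolated singularity is smoothly isomorphic to a polynomial model.

*Proof.* (1) For small $\tau$, the operator $P+\tau^WR=\tau^{-1}\rho_\tau^*(P+R)$ is defined and Nijenhuis on $B_1$. By (5.1), $\|\tau^WR\|_p\to0$ as $\tau\to0$. Proposition 6.1 in case (b) gives $\Phi$ with
$$(\rho_\tau\circ\Phi)^*(P+R)=\tau P=\rho_\tau^*P.$$
This proves the smooth case. If $R$ is analytic, the Taylor series of this isomorphism shows that $P+R$ is formally isomorphic to $P$. By Theorem 3.4(1), it is analytically isomorphic to $P$.

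(2) Apply Theorem 3.4 to the Taylor series of the germ. By Borel's lemma, the formal change of coordinates is the Taylor series of a smooth one. After this change, the germ is $P+R$, where $P$ is a polynomial model and $R$ is flat. Now apply (1). ∎

Thus every isolated singularity is finitely determined, which is the property called $C^k$-stability in [BKM1]. Theorem 5.2 also applies to all isolated singularities, in all three categories.

Linear Nijenhuis operators are the right multiplication operators of left-symmetric algebras. An algebra is called *non-degenerate* if every Nijenhuis operator that vanishes at the origin and has this linear part is linearizable [BKM1, Ko1].

**Corollary 7.2.** Let $\mathfrak a$ be a real left-symmetric algebra such that no nonzero element of $\mathfrak a\otimes\mathbb C$ has nilpotent right multiplication. Then $\mathfrak a$ is non-degenerate in the smooth and analytic categories.

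*Proof.* The linear operator is a polynomial model with all $w_j=1$. Terms of order at least two have positive weight, so Theorem 7.1(1) applies. ∎

The hypothesis is preserved under direct products. It holds for the diagonal algebra and for six of the eight algebras in [MS], namely all except $\mathfrak s_3$ and $\mathfrak s_4$.

### 7.2. The Poincaré lemma

We call a smooth germ $P$ *structurally stable* if the following holds for every small neighbourhood $V$ of the origin. Each Nijenhuis operator on $V$ that is sufficiently $C^\infty$-close to $P$ has, at some point of $V$, a germ isomorphic to the germ of $P$ at the origin.

**Theorem 7.3** (Poincaré lemma for isolated singularities). Let $P$ be a formal, analytic or smooth Nijenhuis germ with an isolated singularity. The following are equivalent.

1. $\mathrm H^k_{\mathrm{FN}}(P)=0$ for all $k$.
2. $\mathrm H^1_{\mathrm{FN}}(P)=0$.
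3. $P$ has a unity.
4. The subgroup $\Gamma\subset\mathrm{ABr}_n$ of its complexified model is the preimage of a subgroup of $\mathrm{Br}_n$.
5. There is a differential operator $h$ with $dh+hd=\mathrm{Id}$.

In the smooth category, they are also equivalent to:

6. $P$ is structurally stable.

*Proof.* By Theorems 3.4 and 7.1, we may assume that $P$ is a polynomial model. If $P$ has a unity in any category, the component of weight $-1$ of its Taylor series is a polynomial unity. A complex unity of a real model is real, by uniqueness.

The implications (5)⇒(1)⇒(2) are clear. If (2) holds, the cocycle $\mathrm{Id}$ equals $d(-e)=\mathcal L_eP$ for some $e$, which is (3). Theorem 3.5 gives (3)⇔(4), and Theorem 4.1 gives (3)⇒(5).

In the smooth category, (5)⇒(6) follows from Proposition 6.1 in case (a), after rescaling a small ball to $B_1$.

Finally, assume (6). For small $c\neq0$, the germ of $P+c\,\mathrm{Id}$ at some point $q$ is isomorphic to the germ of $P$ at the origin. The only eigenvalue of $P(q)$ is then $-c$, so $P$ is invertible near $q$. By (1.1), $P^{-1}E$ is a unity of $P$ near $q$, and hence of $P+c\,\mathrm{Id}$. Transporting it to the origin gives (3). ∎

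One part of this theorem extends to arbitrary singularities, by general results on differential operators.

**Proposition 7.4.** Let $P$ be any real analytic Nijenhuis germ. Suppose that the holomorphic Frölicher–Nijenhuis complex of its complexification is an exact complex of sheaves near the origin. Then (5) and (6) of Theorem 7.3 hold. In particular, the smooth Poincaré lemma holds.

*Proof.* Let $V$ be a complex neighbourhood on which the complex is exact. By Cartan's Theorem B, its sections over any polydisc in $V$ form an exact complex of nuclear Fréchet spaces. Exactness is preserved by the completed tensor product with the holomorphic functions on a second polydisc. Hence $\mathrm C^\bullet(\mathcal O_{V\times V})$ is exact, where $d$ acts in the first variable.

We use two facts from [SKK, Chapter II]. First, the local cohomology of $\mathcal O_{V\times V}$ along the diagonal is concentrated in degree $n$, where it is the sheaf $\mathcal D^\infty$ of differential operators of infinite order. Second, $\mathcal D^\infty$ is faithfully flat over the sheaf $\mathcal D$ of holomorphic differential operators.

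By the first fact, $\mathrm C^\bullet(\mathcal D^\infty)$ is exact. By the second, so is $\mathrm C^\bullet(\mathcal D)$. Its stalk at the origin is a bounded exact complex of free modules, and is therefore contractible. The real part of a contracting homotopy gives (5). Proposition 6.1 then gives (6). ∎

**Remark 7.5.** Suppose that $P$ has an isolated singularity and $P(0)$ has arbitrary spectrum. By the splitting theorem, $P$ is a product of factors with isolated singularities. After a shift, Theorems 3.4 and 7.1 apply to each factor; a smooth factor with non-real eigenvalues is holomorphic. So $P$ is again polynomial in suitable coordinates.

A unity splits over the factors, and so is polynomial too. The case $b=1$ of Theorem 4.1 uses only that $P$ is polynomial, has a unity, and has a finite characteristic map. Hence (1), (2), (3) and (5) of Theorem 7.3 are equivalent for every spectrum.

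## 8. Computational examples: reflection groups, planar graphs and modular curves

In this section, we work over $\mathbb C$ and use Proposition 3.3 to construct isolated singularities.

**Example 8.1.** For $P=\operatorname{diag}(x_1,\dots,x_n)$, the characteristic map is the quotient by the symmetric group. The corresponding subgroup of $\mathrm{Br}_n$ is the pure braid group. Theorem 7.3 recovers the Poincaré lemma of [SWZZ].

**Example 8.2.** Let $G$ be an irreducible finite Coxeter group or, more generally, an irreducible well-generated complex reflection group. Let $d_1\le\dots\le d_n$ be its degrees. For suitable basic invariants $f_1,\dots,f_n$, its discriminant is
$$\Delta_G=f_n^n+\alpha_2f_n^{n-2}+\dots+\alpha_n,\qquad\alpha_i\in\mathbb C[f_1,\dots,f_{n-1}].$$
The Lyashko–Looijenga map $(\alpha_2,\dots,\alpha_n)$ is finite, and it is unbranched over the polynomials with distinct roots [Be, Theorem 5.3].

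Hence $\Delta_G(f_1,\dots,f_{n-1},f_n+t)$ is the characteristic polynomial of a model on $\mathbb C^n/G$. It has weights $d_j/d_n$ and multiplicity $n!\,d_n^n/|G|$. By Theorem 7.3, it satisfies the Poincaré lemma.

**Example 8.3.** Since $\mathrm{Br}_2\cong\mathbb Z$, in dimension two there is at most one singularity of each multiplicity $m$ that satisfies the Poincaré lemma. It is
$$P=\begin{pmatrix}x&\frac m2\,y^{m-1}\\[2pt]\frac2m\,y&x\end{pmatrix},\qquad m\ge1,$$
with eigenvalues $x\pm y^{m/2}$.

Singularities without a unity are far more numerous.

**Proposition 8.4.** Two-dimensional polynomial models with $w_1=w_2=1/r$, up to isomorphism, are in bijection with connected graphs with $r$ edges embedded in the oriented sphere. For each of them,
$$\dim\mathrm H^2_{\mathrm{FN}}-\dim\mathrm H^1_{\mathrm{FN}}=2(r-1)^2.$$

*Proof.* Here $\sigma_1$ and $\sigma_2$ are coprime binary forms of degrees $r$ and $2r$. They define a rational function $\beta=4\sigma_2/\sigma_1^2$ of degree $2r$ on $\mathbb P^1$. In an affine coordinate, $\det J$ is proportional to $2\sigma_1'\sigma_2-\sigma_1\sigma_2'$. It vanishes exactly at the multiple zeros of $\sigma_1$ and at the critical points of $\beta$ that are not poles.

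Since $\Delta=\sigma_1^2-4\sigma_2$, the condition of Proposition 3.3 says that all poles of $\beta$ are double and all its finite critical values lie in $\{0,1\}$. Up to Möbius transformations, such functions correspond to the graphs $\beta^{-1}([-\infty,0])$, by the theory of dessins d'enfants [LZ].

The function $\beta$ determines $(\sigma_1,\sigma_2)$ up to replacement by $(c\sigma_1,c^2\sigma_2)$, which is induced by a dilation. The formula follows from (5.2) and $\mathrm H^0_{\mathrm{FN}}=0$. ∎

For $r=1$, the segment and the loop give the algebras $\mathfrak c_5$ and $\mathfrak b_4$ of [Ko1].

**Proposition 8.5.** Every torsion-free subgroup of $\mathrm{PSL}_2(\mathbb Z)$ of genus zero and index $6r$ defines a three-dimensional polynomial model of multiplicity $6r^2$ that satisfies the Poincaré lemma. Non-conjugate subgroups give non-isomorphic models.

*Proof.* The modular curve is $\mathbb P^1$. On it, the function $j/1728$ has triple zeros, takes the value $1$ with multiplicity two, and has no other finite critical values. Hence
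$$\frac j{1728}=\frac{4g_2^3}{4g_2^3+27g_3^2}$$
for coprime square-free forms $g_2(y,z)$ and $g_3(y,z)$ of degrees $2r$ and $3r$.

The coefficients of $(t-x)^3+g_2(t-x)+g_3$ define a finite map, with weights $(1,1/r,1/r)$. In an affine coordinate on $\mathbb P^1$, its Jacobian is proportional to $3g_2'g_3-2g_2g_3'$. This vanishes only at cusps, where $4g_2^3+27g_3^2=0$. So the map is branched only along $\Delta=0$, and Proposition 3.3 and Theorem 7.3 apply.

An isomorphism of models preserves $x$, $g_2$ and $g_3$, and is linear in $(y,z)$. It therefore identifies the two coverings $j$, so the subgroups are conjugate. ∎

For $r=1$, the group $\Gamma(2)$ gives $\operatorname{diag}(x_1,x_2,x_3)$, and $\Gamma_0(4)$ gives the algebra $\mathfrak s_1$ of [MS].
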